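\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\bk}{\mathbf k}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\OG}{OG}
\DeclareMathOperator{\End}{End}

\begin{document}
\begin{abstract}
We determine how many subset sums of $n$ distinct residues modulo a prime can fall into $m$ residue classes. This solves the Erd\H os--Moser problem in $\F_p$: as over the reals, the set $\{0,1,-1,2,-2,\dots\}$ is extremal. We solve the same problem for subsets of a given size, and for sets without opposite elements. We also extend the bounds to abelian groups without elements of small order. The proofs study the kernel of multiplication by an equivariant cohomology class in two ways: at the fixed points of a torus, and through its leading term.
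\end{abstract}
\title[The Erd\H os--Moser problem modulo a prime]{The Erd\H os--Moser problem modulo a prime using equivariant cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
Our aim is to show that torus localization controls how often a restricted sum takes each of its values, and that the resulting bounds are exact.

For finite subsets $A$ and $M$ of an abelian group, let $N(A,M)$ be the number of subsets of $A$ whose sum lies in $M$. Let $N_k(A,M)$ be the number of such subsets with $k$ elements.

\subsection{Known results}
Erd\H os and Moser asked how many subsets of a set of $n$ real numbers can have the same sum \cite{erdos}. S\'ark\"ozy and Szemer\'edi \cite{ss} found the order of magnitude $2^nn^{-3/2}$. The exact answer comes from the work of Stanley \cite{stanley} (see also \cite{proctor}):

\begin{theorem*}
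Fix $|A|=n$ and $|M|=m$, where $A,M\subset\mathbb R$. Then $N(A,M)$ is largest when $A$ consists of the first $n$ terms of $0,1,-1,2,-2,\dots$, and $N_k(A,M)$ is largest when $A=\{0,1,\dots,n-1\}$. In both cases $M$ is a suitable interval of integers.
\end{theorem*}

The proof orders the subsets so that their sums increase, and bounds antichains by the hard Lefschetz theorem. Neither step is available modulo a prime $p$.

The study of the modular problem goes back to Erd\H os and Heilbronn \cite{eh}. They proved that $N(A,\{t\})=(1+o(1))2^n/p$ if $n^3/p^2\to\infty$, and they used the residues $1,-1,2,-2,\dots$ to show that this condition is needed. The problem of bounding $N_k(A,\{t\})$ in $\F_p$ was posed by Costa \cite{costa}. In their work on Graham's rearrangement conjecture, Pham and Sauermann \cite{ps} proved that
\[ N_k(A,\{t\})\le\binom nk\left(\frac1p+O\Big(\frac1{n\sqrt k}\Big)\right) \]
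in a wide range of $k$. For anti-concentration in other abelian groups see Nguyen, Tran and Vu \cite{ntv}.

As far as we know, the exact maxima in $\F_p$ have remained open. Exact results were available in three neighbouring situations.
\begin{itemize}
\item \emph{The summands need not be distinct.} These are Pollard's theorem \cite{pollard} and the modular Littlewood--Offord theorem of Vaughan--Wooley \cite{vw} and Griggs \cite{griggs}.
\item \emph{There are two summands.} Caldeira and Dias da Silva \cite{cds} proved the analogue of Pollard's theorem for $N_2$.
\item \emph{Only the number of different sums is asked for.} For $k$-element subsets this is the Dias da Silva--Hamidoune theorem \cite{dsh}. For all subsets of a set with $A\cap(-A)=\emptyset$ it is a theorem of Balandraud \cite{bal}.
\end{itemize}

Feh\'er and Nagy \cite{fn} gave a geometric proof of the Dias da Silva--Hamidoune theorem. The $k$-term sums are the values of an equivariant class $\hat h$ at the fixed points of a Grassmannian. If all of them lie in $M$, then $\prod_{c\in M}(\hat h-c)$ vanishes at every fixed point. But the constants $c$ do not affect an integral of top degree, and that integral is the degree of a projective variety. This idea is our starting point.

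\subsection{New results}
For a polynomial $P=\sum b_jq^j$ of degree $d$ and an integer $m\ge0$ put
\begin{equation}\label{eq:gamma}
 \Gamma_{p,m}(P):=\sum_{j\,:\ 2j-d\,\in\,(-m,m]+2p\Z} b_j .
\end{equation}
In words, we wrap the coefficients around a cycle of length $p$ and add up the $m$ entries in the middle. For $m\ge p$ we get $P(1)$. We need the Gaussian binomial coefficient $\binom nk_q$ and the polynomials
\[ B_n:=\prod_{i=1}^n(1+q^i),\qquad C_n:=B_{\lceil n/2\rceil}B_{\lfloor n/2\rfloor}. \]

The first result solves the Erd\H os--Moser problem modulo a prime.

\begin{theorem*}{\bf\ref{thm:em}}
Let $p$ be an odd prime and let $A,M\subset\F_p$ with $|A|=n\ge1$ and $|M|=m$. Then
\[ N(A,M)\le 2\,\Gamma_{p,m}(C_{n-1}), \]
and if $0\notin A$, then $N(A,M)\le\Gamma_{p,m}(C_n)$. The bounds are attained by the first $n$ terms of $0,1,-1,2,-2,\dots$ and of $1,-1,2,-2,\dots$ respectively, with $M$ an interval.
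\end{theorem*}

Grassmannians give the answer for subsets of a given size:

\begin{theorem*}{\bf\ref{thm:slice}}
Let $p$ be a prime, let $A,M\subset\F_p$ with $|A|=n$ and $|M|=m$, and let $0\le k\le n$. Then
\[ N_k(A,M)\le\Gamma_{p,m}\left(\tbinom nk_q\right). \]
The bound is attained by $A=\{0,1,\dots,n-1\}$, with $M$ an interval.
\end{theorem*}

Orthogonal Grassmannians give the answer for \emph{asymmetric} sets, that is, sets with $A\cap(-A)=\emptyset$. They play the role of sets of positive numbers.

\begin{theorem*}{\bf\ref{thm:asym}}
Let $p$ be an odd prime and let $A,M\subset\F_p$ with $|A|=n$ and $|M|=m$. If $A$ is asymmetric, then
\[ N(A,M)\le\Gamma_{p,m}(B_n). \]
The bound is attained by $A=\{1,\dots,n\}$, with $M$ an interval.
\end{theorem*}

Nothing is assumed about the size of $p$. Applied to the complement of $M$, the theorems give exact lower bounds as well. In Theorem \ref{thm:groups} we show that the upper bounds hold, for the same values of $n$, in every abelian group whose nonzero elements have order at least $p$. The torsion-free case is Stanley's theorem.

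The proofs have two steps. First, instead of integrating $\prod_{c\in M}(\hat h-c)$, we multiply by it. By localization the kernel counts the sums lying in $M$, while the leading term $h^m$ depends neither on $A$ nor on $M$. Second, we find the kernel of $h^m$ from a substitute for the hard Lefschetz theorem modulo $p$. The geometric facts we use are collected in the appendix.

\section{Warmup: Pollard's theorem and multiplication by the hyperplane class}\label{sec:warmup}
We introduce both steps by proving the following form of Pollard's theorem \cite{pollard}. Only the method is of interest here.

\begin{theorem}\label{thm:pollard}
Let $A_1,\dots,A_s\subset\F_p$ have sizes $n_i\ge1$, and let $M\subset\F_p$ have size $m$. At most
$\Gamma_{p,m}\big(\prod_i(1+q+\dots+q^{n_i-1})\big)$
elements of $A_1\times\dots\times A_s$ have their sum in $M$.
\end{theorem}

Cohomology has coefficients in $\F_p$ unless we say otherwise. We call a connected smooth complex projective variety \emph{even} if its integral cohomology is free and vanishes in odd degrees. For such an $X$, with a given class $h\in H^2(X)$, we write
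\[ P_X:=\sum_j\dim H^{2j}(X)\,q^j,\qquad \kappa_m(X):=\dim\ker\big(h^m\colon H^*(X)\to H^*(X)\big). \]
On a subvariety we use the restriction of $h$. On a product we use the sum of the classes of the factors.

\subsection{The localization bound}
Let $T$ be a torus with character lattice $\Lambda$. Then $R:=H_T^*(\mathrm{pt};\Z)$ is the symmetric algebra of $\Lambda$. If $T$ acts on $X$, the letter $F$ runs through the components of the fixed point set, and $\nu_F$ is the normal bundle of $F$. We recall the Atiyah--Bott--Berline--Vergne (ABBV) formula.

\begin{proposition}[\cite{ab,bv}]
For $y\in H_T^*(X;\Z)$ we have, in the fraction field of $R$,
\begin{equation}\label{eq:abbv}
 \int_Xy=\sum_F\int_F\frac{y|_F}{e(\nu_F)},
\end{equation}
where $e$ is the equivariant Euler class.
\end{proposition}

Take $\hat h\in H^2_T(X;\Z)\otimes\F_p$, and let $h\in H^2(X)$ be its non-equivariant image. Then $\hat h|_F=w_F+h|_F$ for some $w_F\in\Lambda\otimes\F_p$. We call a homomorphism $a\colon\Lambda\to\F_p$ a \emph{regular substitution} if it is nonzero on all weights of all the bundles $\nu_F$.

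\begin{proposition}\label{prop:loc}
Suppose that $X$ and all the components $F$ are even, and let $a$ be a regular substitution. If $(m_c)_{c\in\F_p}$ are non-negative integers with sum $m$, then
\begin{equation}\label{eq:loc}
 \sum_F\kappa_{m_{a(w_F)}}(F)\le\kappa_m(X).
\end{equation}
\end{proposition}

\begin{proof}
Extend $a$ to a ring homomorphism $R\to\F_p$ and put $\cH:=H_T^*(X;\Z)\otimes_R\F_p$. We look in two ways at the kernel of multiplication by
\[ Q:=\prod_{c\in\F_p}(\hat h-c)^{m_c} \]
on $\cH$.

Since $X$ is even, a homogeneous basis $(\sigma_i)$ of $H^*(X;\Z)$ lifts to a homogeneous $R$-basis $(\hat\sigma_i)$ of $H_T^*(X;\Z)$. This gives a basis of $\cH$. For $0\ne y=\sum y_i\hat\sigma_i\in\cH$ let the \emph{leading term} $\bar y$ be the highest nonzero homogeneous component of $\sum y_i\sigma_i\in H^*(X)$. The structure constants of the $\hat\sigma_i$ are those of the $\sigma_i$, up to terms involving basis elements of lower degree. Hence $Qy=0$ implies $h^m\bar y=0$. The leading terms of the elements of a subspace of $\cH$ span a space of the same dimension, so
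\begin{equation}\label{eq:leading}
 \dim\ker Q\le\kappa_m(X).
\end{equation}

On the other hand $H_T^*(F;\Z)=H^*(F;\Z)\otimes R$, so restriction gives a ring homomorphism
\[ \rho\colon\cH\to\bigoplus_FH^*(F). \]
We claim that $\rho$ is bijective. Both sides have dimension $\chi(X)=\chi(X^T)$, so it is enough to prove injectivity. The class $e(\nu_F)$ is the product of the weights of $\nu_F$ plus a nilpotent element. Thus only products of these weights occur as denominators in \eqref{eq:abbv}, and we may apply $a$ to that formula.

Suppose that $y\ne0$ and $\rho(y)=0$. By Poincar\'e duality there is a $\sigma_i$ of degree complementary to $\bar y$ with $\int_X\bar y\sigma_i\ne0$. Classes of degree below the dimension of $X$ integrate to zero, so
\[ \int_Xy\hat\sigma_i=\int_X\bar y\sigma_i\neq0 . \]
By \eqref{eq:abbv} the left hand side is zero. This contradiction proves the claim.

On the summand $H^*(F)$ the class $Q$ acts as $\prod_c(a(w_F)-c+h)^{m_c}$. The factors with $c\ne a(w_F)$ are invertible, because $h$ is nilpotent. Therefore $\dim\ker Q$ is the left hand side of \eqref{eq:loc}.
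\end{proof}

\begin{remark}
The proof of injectivity is the argument of Feh\'er and Nagy \cite{fn}, applied to an arbitrary class. The idea of reading multiplicities of sums from the invariant factors of an operator is due to Caldeira and Dias da Silva \cite{cds}.
\end{remark}

\subsection{A substitute for the hard Lefschetz theorem}
By a \emph{module} we mean a finite dimensional $\Z$-graded vector space over $\F_p$ with an operator $E$ of degree $2$. We call the grading the \emph{level}. On a tensor product $E$ acts as $E\otimes1+1\otimes E$. If $X$ is even of complex dimension $d$, we make $H^*(X)$ a module by giving $H^{2j}(X)$ the level $2j-d$ and letting $E$ be multiplication by $h$.

Put $V_b:=H^*(\PP^{b-1})$, where $h$ is the hyperplane class. It is a single Jordan block occupying the levels $-(b-1),-(b-3),\dots,b-1$. Let $V_b[s]$ be the same module with all levels raised by $s$. We call it a \emph{string} of length $b$. Every module is a direct sum of strings, and by the Krull--Schmidt theorem their multiplicities are well defined.

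In characteristic zero the hard Lefschetz theorem says that all strings are centered at level $0$. Modulo $p$ we ask for less.

\begin{definition}
A module is \emph{balanced} if it is a direct sum of modules $V_b$ with $b<p$ and modules $V_p[s]$ with $s\in\Z$.
\end{definition}

\begin{lemma}\label{lem:tensor}
Direct summands and tensor products of balanced modules are balanced. If $V$ is balanced and $0\le k<p$, then $\bigwedge^kV$ is balanced.
\end{lemma}

\begin{proof}
The statement on summands follows from the Krull--Schmidt theorem. For $2\le b\le p$ consider
\[ V_b\otimes V_2=\F_p[x,y]/(x^b,y^2),\qquad E=x+y. \]
The cokernel of $E$ has dimension $2$, so there are exactly two strings. We have $E^b\cdot1=b\,x^{b-1}y$, where the coefficient $b$ is the degree of the Segre variety $\PP^{b-1}\times\PP^1$. If $b<p$, this is nonzero, so one string is $V_{b+1}$, and by comparing levels the other is $V_{b-1}$. If $b=p$, then $E^p=x^p+y^p=0$, so both strings have length $p$.

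Consequently tensoring with $V_2$ takes balanced modules to balanced modules, and sums of strings of length $p$ to sums of strings of length $p$. It also follows that $V_b$ is a summand of $V_2^{\otimes(b-1)}$ for $1\le b\le p$. Hence, for $b,b'\le p$, the module $V_b\otimes V_{b'}$ is balanced and $V_b[s]\otimes V_p[s']$ is a sum of strings of length $p$. This proves the statement on tensor products. Finally, for $k<p$ antisymmetrization makes $\bigwedge^kV$ a summand of $V^{\otimes k}$.
\end{proof}

\begin{remark}
Lemma \ref{lem:tensor} is not new. It is a graded form of the multiplication rule for Jordan blocks in characteristic $p$ (see Almkvist and Fossum \cite{af}), and it is familiar from the theory of tilting modules for $\mathrm{SL}(2)$.
\end{remark}

\begin{lemma}\label{lem:kernel}
If $X$ is even and $H^*(X)$ is balanced, then $\kappa_m(X)=\Gamma_{p,m}(P_X)$ for all $m\ge0$.
\end{lemma}

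\begin{proof}
For $m\ge p$ both sides equal $\dim H^*(X)$, so let $m<p$. The right hand side is the total dimension of the levels in $W:=(-m,m]+2p\Z$. A string of length $b$ contributes $\min(b,m)$ to $\kappa_m(X)$. We show that it has the same number of levels in $W$.

The levels of $V_p[s]$ represent once each class modulo $2p$ of a given parity, so exactly $m$ of them lie in $W$. The levels of $V_b$ with $b<p$ have absolute value less than $p$, so they lie in $W$ only if they lie in $(-m,m]$. If $b\le m$, all of them do. If $b>m$, they include all $m$ integers of the right parity in $(-m,m]$.
\end{proof}

Let $m_c=1$ for $c\in M$ and $m_c=0$ otherwise. Then Proposition \ref{prop:loc} and Lemma \ref{lem:kernel} give the inequality that we use in the next two sections.

\begin{corollary}\label{cor:main}
Suppose that $X$ is even, $H^*(X)$ is balanced, and $T$ has finitely many fixed points. Let $a$ be a regular substitution and let $M\subset\F_p$. Then at most $\Gamma_{p,|M|}(P_X)$ fixed points $f$ satisfy $a(w_f)\in M$. \qed
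\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:pollard}]
Let $X=\prod_i\PP^{n_i-1}$, with the product of the diagonal tori acting. The module $H^*(X)=\bigotimes_iV_{n_i}$ is balanced, since $n_i\le p$. Substitute the elements of $A_i$ into the characters $t_j$ of the $i$-th torus (see Appendix \ref{app:gr}, with $k=1$). This substitution is regular, because the elements of $A_i$ are distinct. The fixed points correspond to the elements of $A_1\times\dots\times A_s$, and $a(w_f)$ is the corresponding sum. Apply Corollary \ref{cor:main}.
\end{proof}

\section{Subsets of a given size}\label{sec:slice}

\begin{theorem}\label{thm:slice}
Let $p$ be a prime, let $A,M\subset\F_p$ with $|A|=n$ and $|M|=m$, and let $0\le k\le n$. Then
\[ N_k(A,M)\le\Gamma_{p,m}\left(\tbinom nk_q\right). \]
The bound is attained by $A=\{0,1,\dots,n-1\}$, with $M$ an interval.
\end{theorem}

We use the Grassmannian $\Gr_k(\C^n)$, where $h$ is the hyperplane class of the Pl\"ucker embedding. Its Poincar\'e polynomial is $\binom nk_q$.

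\begin{proposition}\label{prop:gr}
If $n\le p$, then $H^*(\Gr_k(\C^n))$ is balanced.
\end{proposition}

\begin{proof}
For $k=n$ the Grassmannian is a point, so assume that $k<n\le p$. Let $v_0,\dots,v_{n-1}$ be a basis of $V_n$ with $Ev_i=v_{i+1}$ and $v_n=0$. Send the Schubert class $\sigma_J$, where $J=\{j_1<\dots<j_k\}$, to $v_{j_1}\wedge\dots\wedge v_{j_k}$. This preserves levels, and by the Pieri rule \eqref{eq:pieri} it commutes with $E$. Thus $H^*(\Gr_k(\C^n))\cong\bigwedge^kV_n$, and Lemma \ref{lem:tensor} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slice}]
Let $A=\{a_1,\dots,a_n\}$; automatically $n\le p$. Let the diagonal torus act on $\Gr_k(\C^n)$ as in Appendix \ref{app:gr}. The fixed points correspond to the $k$-element subsets $I$ of $\{1,\dots,n\}$, we have $w_I=\sum_{i\in I}t_i$, and the tangent weights are of the form $t_i-t_j$ with $i\ne j$. So $t_i\mapsto a_i$ is a regular substitution, and the inequality is Corollary \ref{cor:main}.

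The generating function of the $k$-term sums of the integers $0,\dots,n-1$ is $q^{\binom k2}\binom nk_q$. Hence equality holds if $M$ consists of the residues of $\binom k2+j$ with $-m<2j-k(n-k)\le m$.
\end{proof}

Since the bound is exact for every $m$, it compares the entire distributions.

\begin{corollary}\label{cor:major}
Put $r(t)=N_k(A,\{t\})$ and $r^*(t)=N_k(\{0,\dots,n-1\},\{t\})$ for $t\in\F_p$.
\begin{enumerate}
\item For every convex function $\varphi$ we have $\sum_t\varphi(r(t))\le\sum_t\varphi(r^*(t))$. In particular, for every $u\ge1$,
\begin{equation}\label{eq:pollardtype}
 \sum_t\min(r(t),u)\ge\sum_t\min(r^*(t),u).
\end{equation}
\item For every $t$ we have $\min r^*\le r(t)\le\max r^*$.
\item For every $t$ the difference $\big|r(t)-\frac1p\binom nk\big|$ is less than the largest coefficient of $\binom nk_q$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:slice} the $m$ largest values of $r$ add up to at most the $m$ largest values of $r^*$, with equality for $m=p$. So $r^*$ majorizes $r$. Part (1) is Karamata's inequality, and part (2) follows from the cases $m=1$ and $m=p-1$.

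The coefficient sequence of $\binom nk_q$ is unimodal. If its maximum is $b$, it is therefore a sum of $b$ indicator functions of intervals. The number of elements of a residue class in an interval of $l$ integers differs from $l/p$ by less than $1$. This proves (3) for $r^*$, and by (2) for $r$.
\end{proof}

\begin{remark}
For $u=1$ the right hand side of \eqref{eq:pollardtype} is $\min\{p,k(n-k)+1\}$, which is the Dias da Silva--Hamidoune theorem. For $k=2$ we get the theorem of \cite{cds}. Part (3) says that the deviation from uniformity modulo $p$ never exceeds the answer to the problem over the reals.
\end{remark}

\section{The orthogonal case: the Erd\H os--Moser problem}\label{sec:og}
In this section $p$ is odd. Theorem \ref{thm:slice} treats one size at a time. To treat all subsets at once we use the variety $\OG_n$ of $n$-dimensional isotropic subspaces of $\C^{2n+1}$, as Stanley did over the reals. Here $h$ is the Schubert divisor class, and the Poincar\'e polynomial is $B_n$.

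\begin{theorem}\label{thm:asym}
Let $A,M\subset\F_p$ with $|A|=n$ and $|M|=m$. If $A$ is asymmetric, then
\[ N(A,M)\le\Gamma_{p,m}(B_n). \]
The bound is attained by $A=\{1,\dots,n\}$, with $M$ an interval.
\end{theorem}

The cohomology of $\OG_n$ is the spin representation (compare \cite{proctor}). It is not an exterior power, but its endomorphism algebra is a sum of exterior powers, and this turns out to be enough.

\begin{proposition}\label{prop:og}
If $2n+1\le p$, then $S:=H^*(\OG_n)$ is balanced.
\end{proposition}

\begin{proof}
Identify $S$ with the exterior algebra on $e_1,\dots,e_n$ by sending the Schubert class $\tau_J$, where $J=\{j_1>\dots>j_r\}$, to $e_{j_1}\wedge\dots\wedge e_{j_r}$. For $1\le i\le n$ let $\psi_i$ be left multiplication by $e_i$, and let $\psi_{-i}$ be the corresponding contraction. Let $\psi_0$ act on $\bigwedge^r$ as $(-1)^r$. The operator $\psi_c$ raises the level by $2c$, and
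\begin{equation}\label{eq:clifford}
 \psi_c\psi_{c'}+\psi_{c'}\psi_c=
 \begin{cases}2&\text{if }c=c'=0,\\ 1&\text{if }c=-c'\ne0,\\ 0&\text{otherwise.}\end{cases}
\end{equation}
For $i\ge1$ the operator $\psi_{i+1}\psi_{-i}$ replaces $e_i$ by $e_{i+1}$, while $\psi_1\psi_0$ is right multiplication by $e_1$. So the Pieri rule \eqref{eq:pieriB} reads
\[ E=\sum_{i=0}^{n-1}\psi_{i+1}\psi_{-i}. \]

Make $\End(S)$ a module by letting $E$ act through the commutator. From \eqref{eq:clifford} we get $[E,\psi_n]=0$ and
\[ [E,\psi_c]=\begin{cases}-\psi_{c+1}&\text{if }-n\le c<0,\\ 2\psi_1&\text{if }c=0<n,\\ \psi_{c+1}&\text{if }0<c<n.\end{cases} \]
Hence the $\psi_c$ span a submodule $U\cong V_{2n+1}$, which is balanced. Since $2n<p$, we can define
\[ \Psi\colon\bigoplus_{i=0}^n\bigwedge\nolimits^{2i}U\to\End(S),\qquad
 u_1\wedge\dots\wedge u_j\mapsto\frac1{j!}\sum_{\pi}\operatorname{sgn}(\pi)\,u_{\pi(1)}\cdots u_{\pi(j)}. \]
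It is a map of modules, because $[E,\cdot\,]$ is a derivation.

We check that $\Psi$ is an isomorphism. Both sides have dimension $4^n$. By \eqref{eq:clifford}, a product of an even number of the $\psi_c$ is alternating in its factors modulo shorter even products. By induction on the length, the image of $\Psi$ is therefore the subalgebra spanned by all even products. This subalgebra contains $\psi_0=\prod_{i=1}^n(1-2\psi_i\psi_{-i})$, and so it contains every $\psi_c=(\psi_c\psi_0)\psi_0$. The operators $\psi_{\pm i}$ generate $\End(S)$, so $\Psi$ is onto.

By Lemma \ref{lem:tensor} it follows that $\End(S)$ is balanced. In particular $[E^p,\cdot\,]=[E,\cdot\,]^p=0$. Thus $E^p$ is a nilpotent scalar, that is, $E^p=0$, and the strings of $S$ have length at most $p$.

Poincar\'e duality, twisted by the sign $(-1)^j$ on $H^{2j}$, identifies $S$ with its dual module. So $S\otimes S\cong\End(S)$ is balanced. Let $V_b[s]$ be a string of $S$ with $b<p$. The module $V_b\otimes V_b$ is balanced and its dimension is prime to $p$, so it has a summand $V_{b'}$ with $b'<p$. Then $V_{b'}[2s]$ is a summand of $S\otimes S$, which forces $s=0$.
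\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:asym}]
Let $A=\{a_1,\dots,a_n\}$. The elements $0,\pm a_1,\dots,\pm a_n$ are distinct, so $2n+1\le p$. Let the maximal torus act on $\OG_n$ as in Appendix \ref{app:og}. The fixed points correspond to all subsets $I$ of $\{1,\dots,n\}$, and $w_I=\sum_{i\in I}t_i$. The tangent weights are among $\pm t_i$ and $\pm t_i\pm t_j$ with $i\ne j$. Asymmetry shows that $t_i\mapsto a_i$ is regular, and the inequality follows from Corollary \ref{cor:main}. Equality holds as before, since $B_n$ is the generating function of the subset sums of $\{1,\dots,n\}$.
\end{proof}

An arbitrary set needs a product of two orthogonal Grassmannians.

\begin{theorem}\label{thm:em}
Let $A,M\subset\F_p$ with $|A|=n\ge1$ and $|M|=m$. Then
\[ N(A,M)\le 2\,\Gamma_{p,m}(C_{n-1}), \]
and if $0\notin A$, then $N(A,M)\le\Gamma_{p,m}(C_n)$. The bounds are attained by the first $n$ terms of $0,1,-1,2,-2,\dots$ and of $1,-1,2,-2,\dots$ respectively, with $M$ an interval.
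\end{theorem}

\begin{proof}
Assume first that $0\notin A$. We split $A$ into asymmetric sets of sizes $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$: separate every pair $\{x,-x\}\subset A$, and share out the remaining elements as evenly as possible. The cohomology of
\[ X=\OG_{\lceil n/2\rceil}\times\OG_{\lfloor n/2\rfloor} \]
is balanced by Proposition \ref{prop:og} and Lemma \ref{lem:tensor}, and $P_X=C_n$. Substitute the two parts of $A$ into the characters of the two maximal tori. The fixed points correspond to the subsets of $A$, so Corollary \ref{cor:main} gives $N(A,M)\le\Gamma_{p,m}(C_n)$.

In general choose $x\in A$ such that $A'=A\setminus\{x\}$ does not contain $0$. Then
\[ N(A,M)=N(A',M)+N(A',M-x)\le2\,\Gamma_{p,m}(C_{n-1}). \]

The generating function of the subset sums of the first $n$ terms of $1,-1,2,-2,\dots$ is $C_n$ times a power of $q$. Adjoining $0$ doubles every count. This gives the cases of equality.
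\end{proof}

The proof of Corollary \ref{cor:major} applies equally to Theorems \ref{thm:asym} and \ref{thm:em}. For example, the case $u=1$ of \eqref{eq:pollardtype} for asymmetric sets is Balandraud's bound $\min\{p,\binom{n+1}2+1\}$ on the number of subset sums. We also get an exact version of the equidistribution theorem of Erd\H os and Heilbronn.

\begin{corollary}
If $A$ consists of $2\nu$ distinct nonzero residues, then for every $t\in\F_p$
\[ \sum_{j=0}^{p-1}(-1)^j\cos\frac{\pi j}p\prod_{i=1}^\nu\cos^2\frac{\pi ij}p
 \ \le\ \frac{p\,N(A,\{t\})}{4^\nu}\ \le\ \sum_{j=0}^{p-1}\prod_{i=1}^\nu\cos^2\frac{\pi ij}p, \]
and both bounds are attained. For every $n$-element set $A\subset\F_p$ we have, uniformly in $A$, $p$ and $t$,
\[ \Big|N(A,\{t\})-\frac{2^n}p\Big|\le\Big(\sqrt{24/\pi}+o(1)\Big)\frac{2^n}{n^{3/2}}. \]
\end{corollary}

\begin{proof}
Put $A^*=\{\pm1,\dots,\pm\nu\}$. Theorem \ref{thm:em} with $m=1$ and $m=p-1$ gives
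\[ N\big(A^*,\{-\tfrac{p-1}2\}\big)\le N(A,\{t\})\le N(A^*,\{0\}). \]
Fourier inversion turns the two extremes into the sums above.

For the second statement put $\nu=\lfloor(n-1)/2\rfloor$, and remove $n-2\nu$ elements of $A$ so that the remaining ones are nonzero. As in Corollary \ref{cor:major}(3), the deviation is at most $2^{n-2\nu}$ times the middle coefficient of $B_\nu^2$. By van Lint \cite{vl} this coefficient is asymptotic to $\sqrt{3/\pi}\,4^\nu\nu^{-3/2}$.
\end{proof}

\begin{remark}
Repeated terms can be allowed. Take a sequence of nonzero residues, and let $\mu_1\ge\mu_2\ge\cdots$ be the numbers of its terms in the various classes $\{x,-x\}$. Split it into $\mu_1$ asymmetric sets, the $j$-th one taking a term from each class with $\mu_i\ge j$. The corresponding product of orthogonal Grassmannians shows that at most $\Gamma_{p,m}\big(\prod_i(1+q^i)^{\mu_i}\big)$ subsequences have their sum in $M$. This is attained by taking $\mu_i$ copies of $i$ for each $i$.
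\end{remark}

\section{Abelian groups}\label{sec:groups}
So far the fixed points were isolated. Allowing fixed components of positive dimension lets us pass from a group to a subgroup. For the Dias da Silva--Hamidoune theorem such an extension is due to K\'arolyi \cite{karolyi} for two summands, and to Du and Pan \cite{dp} in general.

\begin{theorem}\label{thm:groups}
Let $p$ be a prime and let $G$ be an abelian group in which every nonzero element has order at least $p$. Let $A,M\subset G$ with $|A|=n\ge1$ and $|M|=m$.
\begin{enumerate}
\item If $n\le p$, then $N_k(A,M)\le\Gamma_{p,m}\big(\binom nk_q\big)$.
\item If $A$ is asymmetric and $2n+1\le p$, then $N(A,M)\le\Gamma_{p,m}(B_n)$.
\item If $p$ is odd and $n\le p$, then $N(A,M)\le2\,\Gamma_{p,m}(C_{n-1})$. If moreover $0\notin A$ and $n<p$, then $N(A,M)\le\Gamma_{p,m}(C_n)$.
\end{enumerate}
All these bounds are attained if $G$ has an element of order $p$.
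\end{theorem}

For the induction we need to treat several sets at once.

\begin{definition}
A \emph{slice} is a set $A\subset G$ of size $n\le p$ together with a number $0\le k\le n$. Its \emph{selections} are the $k$-element subsets of $A$, and its variety is $\Gr_k(\C^n)$.

For odd $p$, a \emph{cube} is an asymmetric set $A\subset G$ of size $n$ with $2n+1\le p$. Its selections are all subsets of $A$, and its variety is $\OG_n$.

A \emph{$p$-system} $\cA$ is a finite family of slices and cubes. A selection of $\cA$ is a selection from each member, and its sum is the sum of all selected elements. We write $N(\cA,M)$ for the number of selections with sum in $M$. We write $X_\cA$ for the product of the varieties of the members, and $P_\cA$ for its Poincar\'e polynomial.
\end{definition}

By Propositions \ref{prop:gr} and \ref{prop:og} and Lemmas \ref{lem:tensor} and \ref{lem:kernel}, every $p$-system satisfies
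\begin{equation}\label{eq:system}
 \kappa_m(X_\cA)=\Gamma_{p,m}(P_\cA).
\end{equation}
Theorem \ref{thm:groups} follows from the next proposition. For part (3) one splits $A$ as in the proof of Theorem \ref{thm:em}.

\begin{proposition}\label{prop:system}
Suppose that every nonzero element of $G$ has order at least $p$. Then $N(\cA,M)\le\Gamma_{p,|M|}(P_\cA)$ for every $p$-system $\cA$ in $G$ and every finite $M\subset G$.
\end{proposition}

First we compare different primes.

\begin{lemma}\label{lem:mono}
If $\ell\ge p$, then $\Gamma_{\ell,m}(P_\cA)\le\Gamma_{p,m}(P_\cA)$.
\end{lemma}

\begin{proof}
This is clear for $m\ge p$, so let $m<p$. Write $P_\cA=\sum b_jq^j$, let $d$ be its degree, and put $b_j=0$ outside $[0,d]$. By the hard Lefschetz theorem over $\C$, the $b_j$ weakly increase up to $j=d/2$ and weakly decrease afterwards. We have
\[ \Gamma_{\ell,m}(P_\cA)=\sum_{-m<2j-d\le m}\ \sum_{s\in\Z}b_{j+s\ell}, \]
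and similarly for $p$. For these $j$ and for $s\ne0$, the number $j+sp-d/2$ has the sign of $s$. Hence $b_{j+s\ell}\le b_{j+sp}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:system}]
We may assume that $G$ is finitely generated. Reduce its free part modulo a prime larger than $p$, chosen so large that no two elements of $M$, of the members of $\cA$ or of their negatives become equal. The number $N(\cA,M)$ can only increase. So we may assume that $G$ is finite.

We use induction on $|G|$, for all $p$ simultaneously. If $G=0$, there is one selection and $P_\cA=1$, so the claim holds. Otherwise let $\ell\ge p$ be the least prime divisor of $|G|$. A $p$-system is also an $\ell$-system, so by Lemma \ref{lem:mono} we may assume that $p=\ell$. Choose a surjection $\pi\colon G\to\F_p$ with kernel $K$. Let $m_c$ be the number of elements of $M$ in $\pi^{-1}(c)$.

Replacing an element $x$ of a cube by $-x$ gives another cube and translates all sums by $-x$. After such replacements, and the corresponding translation of $M$, we may assume that no cube has two elements with opposite nonzero images under $\pi$.

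Now cut each member $A$ of $\cA$ into its nonempty fibres under $\pi$. If $A$ is a cube, we set aside the fibre $A\cap K$. List all the other fibres of all members as $A_1,\dots,A_s$, and let $\alpha_j\in\F_p$ be the image of $A_j$. The \emph{type} of a selection is the vector $\bk=(k_1,\dots,k_s)$, where $k_j$ is the number of elements selected from $A_j$. Put $c(\bk)=\sum_jk_j\alpha_j$.

Fix $g_j\in A_j$ for each $j$. The selections of type $\bk$ correspond to the selections of a $p$-system $\cA_\bk$ in $K$. It consists of the slices $(A_j-g_j,k_j)$ and of the cubes $A\cap K$ that were set aside. The correspondence lowers each sum by $\sum_jk_jg_j$, so the target set in $K$ has $m_{c(\bk)}$ elements. By the induction hypothesis and \eqref{eq:system},
\begin{equation}\label{eq:induct}
 N(\cA,M)\le\sum_\bk\kappa_{m_{c(\bk)}}(X_{\cA_\bk}).
\end{equation}

On the other hand, let a torus with characters $t_1,\dots,t_s$ act on $X_\cA$, using on each factor the action described in the appendix. The space $W_j$ there has dimension $|A_j|$, and for a cube $A$ the space $W_0$ has dimension $2|A\cap K|+1$. The fixed components are exactly the varieties $X_{\cA_\bk}$. The class $h$ restricts to their own class $h$, and $w_F=\sum_jk_jt_j$.

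The substitution $t_j\mapsto\alpha_j$ is regular. Indeed, within a slice the $\alpha_j$ are distinct, and within a cube they are distinct and nonzero, no two are opposite, and $p$ is odd. Proposition \ref{prop:loc} therefore bounds the right hand side of \eqref{eq:induct} by $\kappa_{|M|}(X_\cA)$. By \eqref{eq:system} this equals $\Gamma_{p,|M|}(P_\cA)$.
\end{proof}

\section{Concluding Remarks}
The equivariant cohomology in our proofs can be translated into linear algebra, in the style of \cite{dsh} and \cite{proctor}. The geometry explains where the answers come from. The dimension of the variety governs the number of different sums, as observed in \cite{fn}, and its Betti numbers, wrapped around a cycle of length $p$, govern their multiplicities.

We have not described all the cases of equality. It would also be interesting to treat composite moduli exactly, as Griggs did for sequences. Suppose that $A\subset\Z/r\Z$ and that the difference of any two distinct elements of $A$ is a unit. Is $N_k(A,M)\le\Gamma_{r,|M|}\big(\binom nk_q\big)$? Theorem \ref{thm:groups} gives this only with the least prime divisor of $r$ in place of $r$.

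\appendix
\section{Schubert classes and fixed components}
The varieties below have cell decompositions by Schubert cells, so they are even. In both cases $\cS$ denotes the tautological subbundle, and $t_1,\dots,t_s$ is a basis of the character lattice of $T$.

\subsection{$\Gr_k(\C^n)$}\label{app:gr}
See \cite[Chapter 9]{fulton}. The Schubert classes $\sigma_J$ form a basis of the cohomology. They are indexed by the $k$-element subsets $J$ of $\{0,\dots,n-1\}$, and $\sigma_J$ has complex degree $\sum_{j\in J}j-\binom k2$. For $h=c_1(\cS^*)$ the Pieri rule is
\begin{equation}\label{eq:pieri}
 h\,\sigma_J=\sum_{\substack{j\in J,\ j+1\notin J\\ j<n-1}}\sigma_{(J\setminus\{j\})\cup\{j+1\}}.
\end{equation}

Write $\C^n=W_1\oplus\dots\oplus W_s$ and let $T$ act on $W_j$ with weight $-t_j$. An invariant subspace is a direct sum of subspaces $L_j\subset W_j$. So the fixed components are the products $\prod_j\Gr_{k_j}(W_j)$ with $\sum k_j=k$. The tangent space at a fixed point is a quotient of $\mathfrak{gl}_n$, so the normal weights are of the form $t_i-t_j$ with $i\ne j$. We take $\hat h=c_1^T(\cS^*)$. It restricts to $\sum_jk_jt_j+\sum_jc_1(L_j^*)$.

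\subsection{$\OG_n$}\label{app:og}
See \cite{hb}. The Schubert classes $\tau_J$ form a basis of the cohomology. They are indexed by all subsets $J$ of $\{1,\dots,n\}$, and $\tau_J$ has complex degree $\sum_{j\in J}j$. The class $h=\tau_{\{1\}}$ satisfies $2h=c_1(\cS^*)$, and the Pieri rule is
\begin{equation}\label{eq:pieriB}
 h\,\tau_J=\sum_{J'}\tau_{J'}.
\end{equation}
Here $J'$ is obtained from $J$ either by replacing an element $j<n$ with $j+1\notin J$, or by adjoining $1\notin J$.

Write $\C^{2n+1}=W_0\oplus\bigoplus_{j=1}^s(W_j\oplus W_j^*)$ as an orthogonal sum, where $W_j$ and $W_j^*$ are isotropic and dually paired. Put $n_j=\dim W_j$ for $j\ge1$, and $\dim W_0=2n_0+1$. Let $T$ act on $W_j$, $W_j^*$ and $W_0$ with weights $-t_j$, $t_j$ and $0$. An invariant maximal isotropic subspace has the form
\[ L_0\oplus\bigoplus_j(L_j\oplus L_j^\perp), \]
where $L_0\subset W_0$ is maximal isotropic, $L_j\subset W_j$ is arbitrary, and $L_j^\perp\subset W_j^*$ is its annihilator. So the fixed components are the products $\OG_{n_0}\times\prod_j\Gr_{k_j}(W_j)$ with $0\le k_j\le n_j$.

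The tangent space at a fixed point is a quotient of $\mathfrak{so}_{2n+1}\cong\bigwedge^2\C^{2n+1}$. So the normal weights are among $\pm t_i$, $\pm2t_i$ and $\pm t_i\pm t_j$ with $i\ne j$, and $\pm2t_i$ occurs only if $n_i\ge2$. Since $(L_j^\perp)^*\cong W_j/L_j$, the class $c_1^T(\cS^*)$ restricts to
\[ \sum_j(2k_j-n_j)t_j+c_1(L_0^*)+2\sum_jc_1(L_j^*). \]
For odd $p$ we take $\hat h=\frac12\big(c_1^T(\cS^*)+\sum_jn_jt_j\big)$. It restricts to $\sum_jk_jt_j$ plus the sum of the classes $h$ of the factors.

\end{document}
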